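\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\rank}{rank}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newenvironment{pf}{\noindent{\bf Proof:}}{$\Box$\par\medskip}

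\begin{document}

\title{Discrete Series for Quantized Real Semisimple Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A quantum symmetric pair determines a quantization of a real semisimple Lie group. We prove the quantum version of Harish-Chandra's theorem on the discrete series, for every real form and every $0<q<1$: square integrable irreducible representations exist if and only if $\rank\g=\rank\kk$. We classify them, compute their formal degrees, and establish a Blattner formula for their $K$-types. We also determine the spectral measure of the invariant differential operators on every homogeneous vector bundle over a noncompact quantum symmetric space.
\end{abstract}

\section*{Introduction}

Much is known about harmonic analysis on compact quantum symmetric spaces. Letzter related their zonal spherical functions to Macdonald polynomials ([L2]) and proved a Harish-Chandra isomorphism for their invariant differential operators ([L3]). The goal announced in [L3] was a noncompact theory, although the noncompact groups then had no satisfactory quantization. De Commer has since built one from Letzter's coideal subalgebras ([D], see also [DD2]). Its representations have been analyzed for $SL(2,\mathbf R)$ ([DD1]) and for complex groups ([VY1], [VY2]). An earlier model of $SU(1,1)$ is treated in [KS] and [GKK]. For a general real form the representation theory has remained open (see [G]). In the classical theory the central result is Harish-Chandra's description of the discrete series ([HC]). This paper proves its quantum counterpart.

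Let $G$ be a simply connected complex semisimple group with Lie algebra $\g$, let $\theta$ be an involution of $G$, and let $K$ and $\kk$ be its fixed points in $G$ and $\g$. Fix $0<q<1$. Let $B$ be the coideal subalgebra of $U_q(\g)$ which quantizes $U(\kk)$, and let $\A$ be the quantized function algebra of the compact symmetric space. The real form of $G$ with Cartan involution $\theta$ is quantized by a crossed product $\D$ of $\A$ and $B$. The regular representation of $\D$ is a sum of spaces $L^2(\delta)$ indexed by the $K$-types $\delta$. These quantize the square integrable sections of the homogeneous vector bundles on the noncompact symmetric space. The discrete series consists of the irreducible subrepresentations of the regular representation.

\medskip\noindent
{\bf Theorem A:} {\it (Theorems 3.4 and 5.1) The discrete series of $\D$ is nonempty if and only if $\rank\g=\rank\kk$.}
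\medskip

Assume that the ranks are equal. Let $T$ be a maximal torus of $G$, with Weyl group $W$, weight lattice $P$, and Weyl denominator $D$. The quantum traces of the universal $K$-matrix single out a point $a\in T$, up to $W$. We show that $a=sq^{-2(\rho_c+\gamma)}$. Here the centralizer of $s$ is a copy of $K$, with Weyl group $W_K$ and half sum of positive roots $\rho_c$. The real vector $\gamma$ is orthogonal to the roots of $K$, so it vanishes when $\kk$ is semisimple. Set
$$\Lambda=\bigcup_{w\in W}a^{-1}w(a)\,q^{2P}\subset T.$$

\medskip\noindent
{\bf Theorem B:} {\it (Theorem 5.1) The discrete series is in bijection with the set of $W_K$ orbits of regular points of $\Lambda$. The representation attached to $t$ has infinitesimal character $Wt$ and formal degree
$$\frac{D(q^{-2\rho})\,|D(t)|}{|D(a)|^2}.$$
Its $K$-types are given by the Blattner formula (5.1).}
\medskip

The part $q^{2P}$ of $\Lambda$ reproduces Harish-Chandra's parameters, and there (5.1) is the classical formula of [HS]. The remaining parts of $\Lambda$ give further families, which the classical group does not have. For $SL(2,\mathbf R)$, for example, $\Lambda=q^{\mathbf Z}\cup-q^{r+\mathbf Z}\subset\C^*$ for a real number $r$.

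Both theorems come from a study of invariant differential operators. We construct an action of $\C[T]^W$ on every representation of $\D$ and compute the moments of its spectral measure $\mu_\delta$ on $L^2(\delta)$.

\medskip\noindent
{\bf Theorem C:} {\it (Lemma 2.3, Theorem 3.4, Proposition 4.3) For every real form and every $K$-type $\delta$, the measure $\mu_\delta$ is a finite sum of absolutely continuous measures on cosets of compact subtori of $T$. It is determined by its moments (2.1). In the equal rank case these are
$$\int\chi_V\,d\mu_\delta=\frac{\chi_V(a^{-1})\,\chi_V(aq^{-2\beta})}{\dim_qV},$$
where $V$ is a simple module and $\beta$ is the highest weight of $\delta$.}
\medskip

The proof computes the Fourier series of $\mu_\delta$ by a finite partial fraction expansion. We do not identify the representations in the continuous spectrum as induced representations.

Several ingredients come from earlier work. The $K$-matrix is that of [BK], [Ko], and [DM]. Our central operators are loops around two punctures, an idea familiar from quantum character varieties ([BBJ]). Lemma 3.1 is a form of the zonotope argument of [SV], and Lemma 3.2 is modeled on the uniqueness part of the residue calculus of [HO]. The realization of quantum symmetric spaces on highest weight modules goes back to Mudrov (see [M]), and a comparison with coideal subalgebras was proposed in [DNTY]. We prove the form of it that we need. Lemma 1.1 is an argument of Bernstein and Gelfand ([BG]), and the traces in Section 5 are relatives of those in [EV].

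The paper is organized as follows. Section 1 fixes notation and states the results that we quote. The invariant differential operators and their moments are the subject of Section 2. Section 3 recovers a measure from such moments and settles the case of unequal rank. Section 4 represents $\A$ on highest weight modules. In Section 5 the discrete series is found in the multiplicity spaces of tensor products of these modules.

\section{Background and Notation}

Let $\Phi\supset\Phi^+$ be the roots and positive roots of $(G,T)$, let $Q$ be the root lattice, and let $\rho$ be the half sum of $\Phi^+$. Set $E=P\ot\mathbf R$, with the usual inner product. Write $t^\lambda$ for the value of $\lambda\in P$ at $t\in T$. For $y\in E$ define $q^y\in T$ by $(q^y)^\lambda=q^{(y,\lambda)}$. Each $t\in T$ is uniquely $sq^{-2y}$ with $s$ unitary and $y\in E$. We call $s$ the {\it phase} of $t$, and we set $\ell(t)=y$, $\bar t=s^{-1}q^{-2y}$, and $T_y=\ell^{-1}(y)$. For $\lambda\in P$ put
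$$A_\lambda(t)=\sum_{w\in W}\sgn(w)t^{w\lambda},\quad D=A_\rho,\quad \chi_\lambda=A_\lambda/D,\quad D_0=D(q^{-2\rho})>0.$$
By Steinberg's theorem, the stabilizer $W_s$ of any $s\in T$ is the Weyl group of $\Phi_s=\{\alpha\in\Phi\,|\,s^\alpha=1\}$. We call $t$ {\it regular} if $D(t)\ne0$. We call $t=sq^{-2y}$ {\it dominant} if $y$ is dominant for $\Phi_s^+=\Phi_s\cap\Phi^+$.

Let $U$ be the simply connected quantized enveloping algebra of $\g$ over $\C$. We use the coproduct $\Delta$, antipode $S$, compact $*$-structure, and $R$-matrix of [DM, Section 1], and we write $\tau(\lambda)$, $\lambda\in P$, for the group-like elements. The letters $V,X,Y$ denote finite-dimensional unitary $U$ modules of type 1, and $\chi_V$ is the character of $V$. The simple module of highest weight $\lambda-\rho$ has character $\chi_\lambda$ and quantum dimension $D(q^{-2\lambda})/D_0$.

The braidings $c_{V,N}$ and $c_{N,V}$ are defined for every $U$ module $N$, and $c_{V,X}^*=c_{X,V}$. Put $c^2_{V,N}=c_{N,V}c_{V,N}$. The ribbon twist $\vartheta$ satisfies $\vartheta_{V\ot X}=c^2_{V,X}(\vartheta_V\ot\vartheta_X)$. For $\Psi\in\End(V\ot N)$ set
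$$\Tr_V(\Psi)=(\tr\ot1)\big(\Psi(\tau(2\rho)\ot1)\big)=(\ev\ot1)(1\ot\Psi)(\coev\ot1),$$
where $\ev:V^*\ot V\to\C$ and $\coev:\C\to V^*\ot V$ are $U$ linear. If $c$ is $c_{V,X}$ or $c_{X,V}^{-1}$, naturality of the braiding with respect to $\ev$ and $\coev$ gives
\begin{equation}
\Tr_V\big((c^{-1}\ot1)(1_X\ot\Psi)(c\ot1)\big)=1_X\ot\Tr_V(\Psi).
\end{equation}

Let $F$ be the locally finite part of $U$ for the left adjoint action. Let $m_V\in\End(V)\ot U$ be the element which acts on each $V\ot N$ as $c^2_{V,N}(\vartheta_V\ot1)$. The matrix entries of the $m_V$, for $V$ simple, form a basis of $F$. The center $Z$ of $U$ is identified with $\C[T]^W$ so that $\Tr_V(\vartheta_V^{-1}m_V)=\chi_V$ ([Jo, Chapter 7], [VY1]). The symmetry $A_\lambda(q^{-2y})=A_y(q^{-2\lambda})$ shows that
\begin{equation}
D_0\Tr_Y(\chi_\lambda\Psi)=D(q^{-2\lambda})\tr(\Psi\tau(-2\lambda))\qquad(\Psi\in\End_U(Y),\ \lambda\in P).
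\end{equation}

Let $M(t)$ be a Verma module on whose highest weight vector $\tau(-2\lambda)$ acts by $(tq^{2\rho})^\lambda$, and let $L(t)$ be its simple quotient. Then $z\in Z$ acts on $M(t)$ by $z(t)$. This determines $M(t)$ up to a twist by a one-dimensional module, and twisting changes neither the action of $F$ nor that of $S^{-1}(F)$. When we compare modules, we choose the twists so that all weights lie in one coset of $P$. For $\lambda$ regular dominant, $F$ contains $\tau(-2\lambda)$ and the products of the Chevalley generators with suitable group-like elements. It follows that $L(t)$ is a simple $F$ module with only scalar endomorphisms.

Let $\OO$ be the category of weight modules with finite-dimensional weight spaces and weights bounded above. Write $[N]$ for the formal character of $N\in\OO$. If $t$ is dominant, then $tq^{-2\beta}\notin Wt$ for every nonempty sum $\beta$ of positive roots. Hence $\Hom_U(M(t),N)$ is exact in $N\in\OO$, and its dimension is the coefficient of $[M(t)]$ in $[N]$. We also use the theorem of Joseph and Letzter that $F$ maps onto the $\ad$-locally finite part of $\End(M(t))$ ([JL]; see [VY1, Chapter 5] for real $q$).

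\begin{lemma}
Let $U\to A$ be an algebra map, and let $A_0\subset A$ be an $\ad$-stable, $\ad$-locally finite subspace with $A_0F\subset A_0$. Let $N$ be an $A$ module lying in $\OO$, and let $M=M(t)$ with $t$ dominant. If $g,g'\in\Hom_U(M,N)$ and $g'(M)\subset A_0g(M)$, then $g'=\Psi g$ for some $\Psi\in A_0$ which commutes with $U$.
\end{lemma}

\begin{pf}
The map $A_0\ot M\to N$, $z\ot m\mapsto zg(m)$, is $U$ linear. So $g'$ lifts to a $U$ map $m\mapsto\sum z_i\ot f_im$ from $M$ to $A_0\ot M$. The tensor $\sum z_i\ot f_i\in A_0\ot\End(M)$ is invariant. By the theorem of Joseph and Letzter and complete reducibility, it lifts to an invariant element of $A_0\ot F$. Take $\Psi=\sum z_if_i$.
\end{pf}

Let $B$ be Letzter's left coideal subalgebra for $\theta$, in the $*$-invariant form of [DM, Section 4]. A {\it $K$-type} is a simple $B$ submodule of some $X$. If $H$ is a direct sum of $K$-types, then so is $V\ot H$. Let $\sigma$ be the diagram automorphism in the outer class of $\theta$, and let $V^\sigma$ be the twist of $V$ by $\sigma$. Recall that $\sigma=1$ if and only if $\rank\g=\rank\kk$. The next theorem lists the properties of $B$ that we need.

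\begin{theorem}
There are $B$ isomorphisms $k_{V,H}:V\ot H\to V^\sigma\ot H$, natural in $V$ and in the sum of $K$-types $H$, with the following properties. Write $\K_V=k_{V,\C}$.
\begin{enumerate}
\item[(i)] $k_{V,X\ot H}=(c_{X,V^\sigma}\ot1)(1\ot k_{V,H})(c_{V,X}\ot1)$.
\item[(ii)] $k_{V\ot X,H}=(1\ot k_{X,H})k_{V,X\ot H}=k_{V,X^\sigma\ot H}(1\ot k_{X,H})$.
\item[(iii)] $k_{V,H}^*=(\zeta\ot1)k_{V^\sigma,H}$ for unitary $H$, where $\zeta$ is a fixed central element of $G$.
\item[(iv)] If $\sigma=1$ and $V$ is simple with spherical highest weight $\lambda$, then $\K_V$ has a nonzero matrix entry from the weight $\lambda$ to the weight $-\lambda$.
\end{enumerate}
Moreover, $\dim\Hom_B(V,\C)$ is the dimension of the space of $\kk$ invariant functionals on the corresponding $\g$ module.
\end{theorem}

Parts (i) and (ii) are due to Balagovi\'c and Kolb ([BK], [Ko]). For real $q$, and for (iii), see [DNTY] and [DM, Section 4]. The $*$-compatible $K$-matrix of [DM] differs from ours by a scalar on each simple module. The scalars which this produces in (iii) are multiplicative by (ii), so they come from the center of $G$. For (iv), recall that $\K_V$ is the product of a unitriangular operator and an invertible operator carrying each weight $\lambda$ to $\Theta\lambda$, where $\Theta$ is the involution of $E$ given by the Satake diagram. A spherical weight satisfies $\Theta\lambda=-\lambda$. The last assertion is Letzter's Cartan--Helgason theorem ([L1]; see [DM, Section 4] for real $q$).

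Let $\A$ be the $*$-algebra of those matrix coefficients $f$ of $U$ with $f(bu)=\epsilon(b)f(u)$ for all $b\in B$ and $u\in U$. It is a $U$ module algebra under $(u\cdot f)(u')=f(u'u)$, and the Haar state $h$ is a faithful invariant state on it. A {\it $\D$ module} is a direct sum of $K$-types with an action of $\A$ such that $b(fv)=(b_{(1)}\cdot f)(b_{(2)}v)$.

The space $\A\ot X$ is a unitary $\D$ module for the inner product $h(f^*g)\langle x,x'\rangle$. Write $L^2(X)$ for its completion, and define $L^2(\delta)$ in the same way for a $K$-type $\delta$. The regular representation of [DD2] is the direct sum over $\delta$ of $\dim\delta$ copies of $L^2(\delta)$.

Let $\NN_X$ be the commutant of $\D$ on $L^2(X)$, and set
$$\HH_X=\End_\D(\A\ot X)=\Hom_B(X,\A\ot X).$$
Right multiplication by an element of $\A$ is bounded. Its adjoint is again a right multiplication, because $h$ has a modular automorphism on $\A$ ([DD2, Section 1.2]). Hence $\HH_X$ is a $*$-subalgebra of $\NN_X$. Since $1\ot X$ is cyclic, the positive functional
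$$\omega(\Psi)=\Tr_X\big((h\ot1)\Psi|_{1\ot X}\big)$$
is faithful on $\NN_X$.

\begin{definition}
An irreducible unitary representation $\pi$ of $\D$ is in the discrete series if $\pi\cong eL^2(X)$ for some $X$ and some projection $e\in\NN_X$. Its formal degree is $\omega(e)$.
\end{definition}

This is the usual von Neumann dimension, normalized so that the compact subgroup has volume one. Theorem 5.1 shows that it does not depend on $X$ or $e$.

\section{Invariant differential operators}

For $\psi\in\Hom_B(X,Y)$, define $\hat\psi\in\Hom(X,Y)\ot\A$ by $\hat\psi(u)=S(u_{(1)})\psi u_{(2)}$. The following facts are direct consequences of the Hopf algebra axioms and $\Delta(B)\subset U\ot B$.

The map $\psi\mapsto\hat\psi$ is a bijection from $\Hom_B(X,Y)$ onto $\Hom_U(X,Y\ot\A)$, with inverse $1\ot\epsilon$. It fixes $U$ linear maps and respects composition, adjoints, and $\psi\mapsto1_V\ot\psi$. In particular it commutes with $\Tr_V$. The entries of the $\hat\psi$ with $Y=\C$ span $\A$. If $H$ is a $\D$ module, then $\hat\psi$ defines a $B$ linear map $X\ot H\to Y\ot H$. This map is $U$ linear if $H$ is a $U$ module with a compatible action of $\A$.

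\begin{definition}
Given a $\D$ module $H$, set $z_V=\Tr_V(\hat\K_V^{-1}k_{V,H})\in\End_B(H)$.
\end{definition}

\begin{lemma}
The operators $z_V$ commute with $\D$ and with all maps of $\D$ modules. The assignment $\chi_V\mapsto z_V$ is an action of $\C[T]^W$. If $H$ is unitary, then $z_V^*=z_{V^\sigma}$.
\end{lemma}

\begin{pf}
Naturality in $H$ and additivity in $V$ are clear. By Theorem 1.2(i) and (1.1),
$$\Tr_V(\hat k_{V,X}^{-1}\,k_{V,X\ot H})=1_X\ot z_V.$$
Let $\psi\in\Hom_B(X,\C)$. By naturality, $1\ot\hat\psi$ intertwines $k_{V,X\ot H}$ with $k_{V,H}$, and it intertwines $\hat k_{V,X}$ with $\hat\K_V$. Hence $\hat\psi(1\ot z_V)=z_V\hat\psi$, so $z_V$ commutes with $\A$.

By Theorem 1.2(ii),
$$\hat\K_{V\ot X}^{-1}k_{V\ot X,H}=(1\ot\hat\K_X^{-1})\,\hat k_{V,X^\sigma}^{-1}k_{V,X^\sigma\ot H}\,(1\ot k_{X,H}).$$
Applying $\Tr_V$ and then $\Tr_X$ gives $z_{V\ot X}=z_Vz_X$.

Let $\Psi\in\End_B(V\ot H)$. The factor $k_{V^*,V\ot H}$ of $k_{V^*\ot V,H}=(1\ot k_{V,H})k_{V^*,V\ot H}$ commutes with $1\ot\Psi$. The whole product is natural with respect to $\ev$ and $\coev$. Therefore $\Tr_{V^\sigma}(k_{V,H}\Psi k_{V,H}^{-1})=\Tr_V(\Psi)$. Theorem 1.2(iii), followed by this identity for $V^\sigma$, yields
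$$z_V^*=\Tr_V(k_{V^\sigma,H}\hat\K_{V^\sigma}^{-1})=\Tr_{V^\sigma}(\hat\K_{V^\sigma}^{-1}k_{V^\sigma,H})=z_{V^\sigma}.$$
This proves the lemma.
\end{pf}

Thus $\C[T]^W$ acts on $L^2(X)$ by elements of $\HH_X$ which are central in $\NN_X$. On an irreducible subrepresentation it acts by evaluation at a point of $T/W$, the {\it infinitesimal character}. The joint spectrum is a compact subset of $T^h/W$, where
$$T^h=\{t\in T\,|\,\bar t\in W\sigma(t)\}.$$
We regard measures on $T^h/W$ as $W$ invariant measures on $T^h$. Let $\mu_\delta$ be the spectral measure of a unit vector $1\ot v$ in $L^2(\delta)$. This vector is cyclic for $\D$, so $\mu_\delta$ has the same null sets as the projection valued measure.

Let $P^\sigma$, $E^\sigma$, and $W^\sigma$ denote fixed points of $\sigma$. For $\lambda\in P^\sigma$, define $\chi^\sigma_\lambda$ by the same formula as $\chi_\lambda$, with $W$ replaced by the reflection group $W^\sigma$ of $E^\sigma$ and $\sgn$ by its sign character. Suppose that $\lambda\in P^\sigma$ is regular dominant, that $V$ has highest weight $\lambda-\rho$, and that $\iota:V^\sigma\to V$ is the isomorphism fixing the highest weight vector. Then $\chi_\lambda^\sigma(t)=\tr(\iota t)$ by [Ja]. These functions form a basis of $\C[P^\sigma]^{W^\sigma}$.

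\begin{lemma}
There are points $a',a_\delta\in T$ such that, for regular dominant $\lambda\in P$,
\begin{equation}
\int\chi_\lambda\,d\mu_\delta=
\begin{cases}
D_0\,\chi^\sigma_\lambda(a')\,\chi^\sigma_\lambda(a_\delta)/D(q^{-2\lambda})&\text{if }\lambda\in P^\sigma,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
\end{lemma}

\begin{pf}
For any $V$ and any $U$ map $\iota:V^\sigma\to V$, the operator $\Tr_V((\iota\vartheta^{-1}\ot1)k_{V,\delta})$ on $\delta$ is a scalar. By naturality, this scalar depends only on the function $t\mapsto\tr(\iota t)$, and it does so linearly. It is multiplicative for tensor products, by Theorem 1.2(i),(ii), the formula for $\vartheta_{V\ot X}$, and (1.1) with $c=c_{X,V}^{-1}$. So it is a character of $\C[P^\sigma]^{W^\sigma}$, and there is $a_\delta\in T$ with
\begin{equation}
\Tr_V\big((\iota\vartheta^{-1}\ot1)k_{V,\delta}\big)=\tr(\iota a_\delta).
\end{equation}
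Now let $V$ be simple with highest weight $\lambda-\rho$. The same argument, applied to $\K^{-1}$ and the reversed braiding, gives $a'$ with $\Tr_V(\vartheta\K_V^{-1}\iota^{-1})=\chi^\sigma_\lambda(a')$ whenever $\lambda\in P^\sigma$.

The projection of $\A\ot\delta$ onto $1\ot\delta$ is $h\ot1$. So the compression of $z_V$ to $1\ot\delta$ is $\Tr_V((\psi\ot1)k_{V,\delta})$, where $\psi=(1\ot h)\hat\K_V^{-1}$. Since $h$ is invariant, $\psi:V^\sigma\to V$ is $U$ linear. It vanishes if $\lambda\notin P^\sigma$. Otherwise it is the multiple of $\iota$ with $\Tr_V(\psi\iota^{-1})=\Tr_V(\K_V^{-1}\iota^{-1})$. This gives (2.1).
\end{pf}

\section{Recovering a measure from its moments}

Call a subset of $T$ {\it conormal} if it is a finite union of sets $Y_i$ with the following property. There is a rational subspace $E_i\subset E$ such that $\ell(Y_i)\subset E_i$ and, for each $\beta\in P\cap E_i$, the function $t^\beta$ has only finitely many arguments on $Y_i$. The set $T^h$ is conormal: if $\bar t=w\sigma(t)$, then $w\sigma$ fixes $\ell(t)$, and $t^\beta$ is real whenever $w\sigma$ fixes $\beta$. For a distribution $\nu$ on a fiber $T_y$, write $\hat\nu(\lambda)=\nu(t^\lambda)$.

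Call a function on $P$ {\it elementary} if it vanishes off a rational subspace $E'$ and is given on $P\cap E'$ by
\begin{equation}
p(\lambda)\,u^\lambda\,\reg\frac{q^{2(\beta,\lambda)}}{\prod_{i=1}^n(1-\kappa_iq^{2(\alpha_i,\lambda)})}.
\end{equation}
Here $p$ is a polynomial, $u\in T$, $\beta\in E'$, $\kappa_i>0$, and the $\alpha_i$ are nonzero rational vectors of $E'$. The symbol $\reg R(\lambda)$ means the constant term at $\eta=0$ of $R(\lambda+\eta\xi)$, for a fixed $\xi\in E'$ orthogonal to no $\alpha_i$. We may assume that $\ell(u)\in E'$. We say that (3.1) is {\it reduced at $y$} if
$$\beta-\ell(u)=-y+\sum r_i\alpha_i,\qquad 0\le r_i\le1,\qquad(y,\alpha_i)=0\ \text{ for all }i.$$

\begin{lemma}
An elementary function is a finite sum of reduced ones, whose denominators divide its own. A function reduced at $y$ equals $\hat\nu$ for a distribution $\nu$ on $T_y$ with conormal support.
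\end{lemma}

\begin{pf}
Consider the identity $(1-x)^{-1}=1+x(1-x)^{-1}$. Up to a scalar and a term with shorter denominator, it lets us replace $\beta$ by $\beta\pm\alpha_i$. Every vector in the span of the $\alpha_i$ is congruent modulo $\sum\mathbf Z\alpha_i$ to some $\sum r_i\alpha_i$ with $0\le r_i\le1$. The first assertion follows by induction on $n$.

Let $s$ be the phase of $u$. On $P\cap E'$ a reduced function equals $p(\lambda)(sq^{-2y})^\lambda g(\lambda)$, where $g(\lambda)$ is the mean over a small circle $|\eta|=\varepsilon$ of
\begin{equation}
q^{2\eta(\ell(u)-y,\xi)}\prod_i\frac{q^{2r_i(\alpha_i,\lambda+\eta\xi)}}{1-\kappa_iq^{2(\alpha_i,\lambda+\eta\xi)}}.
\end{equation}
Each set $(\alpha_i,P)$ is discrete. So one $\varepsilon$ serves for all $\lambda$, and each factor is bounded. Hence our function is $\hat\nu$ for a distribution $\nu$ on $T_y$. Let $E''$ be the orthogonal complement of the $\alpha_i$ in $E'$, and note that $y\in E''$. For $\beta'\in P\cap E''$, the function $g$ is invariant under translation by $\beta'$. So a power of $t^{\beta'}-(sq^{-2y})^{\beta'}$ annihilates $\nu$, and the support of $\nu$ is conormal.
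\end{pf}

The supports of these distributions need not lie in $T^h$, so the Stone--Weierstrass theorem does not compare them with a spectral measure. The next lemma makes the comparison.

\begin{lemma}
Let $\mu$ be a complex measure with compact support in $T^h$. Let $\nu_y$ be distributions on the fibers $T_y$ with conormal supports, all but finitely many of them zero. If $\mu=\sum\nu_y$ on $\C[T]$, then $\nu_y=\mu|_{T_y}$ for all $y$, and $\mu$ is the sum of these restrictions.
\end{lemma}

\begin{pf}
The elements of $\C[T]$ which are real on $T^h$ separate the $W$ orbits in $T^h$. By Bishop's antisymmetry theorem, $\C[T]$ is therefore dense in the continuous functions on each compact subset of $T^h$.

Let $C$ be a finite set containing $0$ and all $y$ with $\nu_y\ne0$. Let $\mu'$ be the part of $\mu$ off $\ell^{-1}(C)$. Put $\nu'_y=\mu|_{T_y}-\nu_y$ for $y\in C$, and $\nu'_y=0$ otherwise. Then $\mu'+\sum\nu'_y$ annihilates $\C[T]$. We must show that the compact set
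$$\Omega=\ell({\rm supp}\,\mu')\cup\{y\,|\,\nu'_y\ne0\}$$
is empty. Suppose not, and choose $x\in\Omega$ of maximal norm. If $x=0$, then $\mu'=0$ and all Fourier coefficients of $\nu'_0$ vanish, which is absurd. So $x\ne0$.

The union of $T^h$ and the supports of the $\nu_y$ is conormal, with subspaces $E_i$ say. Let $E_x$ be the intersection of those $E_i$ which contain $x$. The function $(x,\cdot)$ attains its maximum on $\Omega$ only at $x$. So for each $\beta\in P\cap E_x$ whose direction is close to that of $x$, there is $r$ such that the cap $\{y\in\Omega\,|\,(y,\beta)>r\}$ contains $x$ and is small. We take it so small that it meets no $E_i$ which misses $x$, and contains no point of $C\setminus\{x\}$. Then $t^\beta$ has finitely many arguments on the part of the supports which lies over the cap.

Let $f\in\C[T]$. For $|z|$ large, $\mu'+\sum\nu'_y$ annihilates $f/(z-t^\beta)$. There are three contributions.
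\begin{enumerate}
\item[(a)] Everything outside the cap gives a function holomorphic on $|z|>q^{-2r}$.
\item[(b)] The distribution $\nu'_x$ gives a rational function with poles on the circle $\Gamma$ of radius $q^{-2(x,\beta)}$.
\item[(c)] The part of $\mu'$ over the cap gives the Cauchy transform of a measure $m_f$. This measure is the image under $t^\beta$ of that part of $f\mu'$, so it lives on finitely many radial segments.
\end{enumerate}
The complement of these segments in $|z|>q^{-2r}$ is connected. So the Cauchy transform of $m_f$ agrees almost everywhere on $|z|>q^{-2r}$ with a function holomorphic off $\Gamma$. Applying $\bar\partial$ shows that $m_f$ is carried by $\Gamma$. Thus the part of $\mu'$ which lies over the cap and off the hyperplane $(y-x,\beta)=0$ annihilates every $f$. By the first paragraph it is zero.

Let $\beta$ run through a basis of $E_x$. We find that, near $T_x$, the measure $\mu'$ lives over $x+E_x^\perp$. Since $x\in E_x$ has maximal norm, it lives over $x$. Hence $x$ is isolated in $\Omega$. After adding $x$ to $C$, we have $\nu'_x\neq0$ and $\mu'=0$ near $T_x$. Repeat the argument with the cap $\{x\}$. Now (c) is absent, so the rational function in (b) has no poles and is zero. Its coefficient of $z^{-1}$ at infinity is $\nu'_x(f)$. Thus $\nu'_x=0$, a contradiction.
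\end{pf}

\begin{proposition}
Let $\mu$ be a $W$ invariant complex measure with compact support in $T^h$. Suppose that $I(\lambda)=\int\chi_\lambda\,d\mu$ is a finite sum of elementary functions on $P$, and write $I=\sum_y\hat\nu_y$ by Lemma 3.1. Then
\begin{equation}
\mu=|W|^{-1}\sum_yD\,\nu_y.
\end{equation}
\begin{enumerate}
\item[(i)] If every subspace $E'$ which occurs is proper, then $\mu$ has no atoms.
\item[(ii)] Suppose that in every term $E'=E$, $p$ is constant, and $\alpha_i\in\Phi^+$. Expand the denominators in geometric series, so that $I(\lambda)=\sum_tb(t)t^\lambda$ deep in the dominant chamber. Then $\mu(\{t\})=|W|^{-1}D(t)b(t)$ whenever $\ell(t)$ is dominant for $\Phi^+$.
\end{enumerate}
\end{proposition}

\begin{pf}
Since $\sum_wt^{w\lambda}=\sum_w\sgn(w)\chi_{\lambda+w\rho}(t)$, we have
$$\int t^\lambda d\mu=|W|^{-1}\sum_w\sgn(w)I(\lambda+w\rho).$$
So (3.3) holds on $\C[T]$, and Lemma 3.2 applies.

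Let $t\in T_y$. By Wiener's lemma, $\mu(\{t\})$ is the limit of the means of
$$|W|^{-1}\,t^{-\lambda}\sum_w\sgn(w)\hat\nu_y(\lambda+w\rho)$$
over any sequence of boxes in $P$ whose sides tend to infinity. In case (i) this bounded function vanishes off finitely many affine hyperplanes, so the limit is zero.

In case (ii), the reduction of Lemma 3.1 is compatible with the expansions. An exponential $t^\lambda$ in the expansion of a term reduced at $y$ has $\ell(t)=y-v$, where $v$ is a nonnegative combination of positive roots orthogonal to $y$. If $\ell(t)$ is dominant, then $0\le(v,\ell(t))=-(v,v)$, so $v=0$. Hence for $y$ dominant,
$$\hat\nu_y(\lambda)=\sum_{t\in T_y}b(t)t^\lambda+o(q^{-2(y,\lambda)})$$
as $\lambda$ moves away from all walls of the dominant chamber. The sum here is finite. Taking the boxes deep in that chamber gives (ii).
\end{pf}

\begin{theorem}
Each $\mu_\delta$ is a finite sum of absolutely continuous measures on cosets of compact subtori of $T$. If $\rank\kk<\rank\g$, then $\mu_\delta$ has no atoms, and the discrete series is empty.
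\end{theorem}

\begin{pf}
Let $I_0$ vanish off $P^\sigma$ and be given on $P^\sigma$ by the first line of (2.1), with $\reg$ applied to $1/D(q^{-2\lambda})$. The product $\chi^\sigma_\lambda(a')\chi^\sigma_\lambda(a_\delta)$ is a $W^\sigma$ invariant exponential polynomial in $\lambda$ which vanishes on the walls. Lemma 2.3 therefore gives
$$\int\chi_\lambda\,d\mu_\delta=|W^\sigma|^{-1}\sum_{w\in W}\sgn(w)I_0(w\lambda)\qquad(\lambda\in P).$$
This is a sum of elementary functions in which the $E'$ are conjugates of $E^\sigma$, the $\alpha_i$ are projections of roots, and $\kappa_i=1$. If $\sigma\ne1$, Proposition 3.3(i) shows that $\mu_\delta$ has no atoms. An irreducible subrepresentation of $L^2(\delta)$ would produce an atom at its infinitesimal character. This proves the second assertion.

For the first, cut each $P\cap E'$ along the Weyl chambers into faces $\{\sum n_j\varpi_j\,|\,n_j\ge1\}$, where the $\varpi_j$ are part of a basis of $P$. On a face, $(\alpha_i,\lambda)$ is a combination of the $n_j$ with coefficients of one sign. So each factor of (3.2) is a constant plus a function which decays exponentially in every $n_j$ on which it depends. It follows that $\nu_y$ is a finite sum of products of a smooth function with distributions in single variables $t^{\varpi_j}$, each singular at only one value of its variable.

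The corresponding hypersurfaces stratify $T_y$ by open subsets of cosets of compact subtori. Near a point of a stratum $Y$, choose linear coordinates along $Y$ and across $Y$. There $D\nu_y$ is a finite sum of smooth functions times distributions in the transverse coordinates alone. So for a nonnegative bump function $\varphi$ supported near that point, the projection of $\varphi\,\mu_\delta|_{T_y}$ to $Y$ has a smooth density. Since $\mu_\delta$ is positive, this projection dominates $\varphi\,\mu_\delta|_Y$. Hence $\mu_\delta|_Y$ is absolutely continuous.
\end{pf}

\section{Highest weight modules}

For the rest of the paper we assume that $\rank\g=\rank\kk$, so $\sigma=1$. Write $a$ for the point (2.2) of the trivial $K$-type.

By Theorem 1.2(i),(ii), the matrices $\hat\K_V$ satisfy the same tensor product rule as the $m_V$, and this rule determines the multiplication of $F$. So $m_V\mapsto\hat\K_V$ defines a map of $U$ module algebras
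$$j:F\to\A$$
(compare [KoS], [DM]). We have $j(z)=z(a)$ for $z\in Z$. Since $\Tr_V(\vartheta m_V^{-1})=\chi_{V^*}$, we may take $a'=a^{-1}$ in Lemma 2.3.

By (1.2), applied to $X\ot Y$ for all simple $Y$, we have $(\Tr_X\ot1)\Delta(\chi_\lambda)=\chi_X(q^{-2\lambda})\chi_\lambda$. Apply the map $F\to\End(\delta)$ given by $m_V\mapsto k_{V,\delta}$, and use Theorem 1.2(i) and (2.2). The result is
\begin{equation}
\sum_{\delta'}d_{\delta'}\,\chi_\lambda(a_{\delta'})=\chi_X(q^{-2\lambda})\,\chi_\lambda(a_\delta)\qquad(\lambda\in P),
\end{equation}
where the scalar $d_{\delta'}\ge0$ is $\Tr_X$ of the projection of $X\ot\delta$ onto its $\delta'$ isotypic part. The positivity of these scalars restricts $a$ severely. If $a=sq^{-2x}$, set
$$n_X(y)=\sum_{w\in W_s}\sgn(w)\dim X_{y-wx},$$
where the subscript denotes a weight space.

\begin{lemma}
Every $a_\delta$ is regular. If $a=sq^{-2x}$, then $s^2$ is central in $G$, and $x$ is integral on the coroots of $\Phi_s$.
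\end{lemma}

\begin{pf}
By Weyl's formula, $\chi_\lambda(a_\delta)=\sum_{b\in Wa_\delta}p_b(\lambda)b^\lambda$, where the $p_b$ are nonzero polynomials which are constant only if $a_\delta$ is regular. Choose a generic $\xi\in P$, and choose the representative $a_\delta$ so that $(\xi,\ell(a_\delta))$ is maximal. Let $X$ be simple with extremal weight $n\xi$. For $n$ large, the point $u=a_\delta q^{-2n\xi}$ has $\ell(u)$ on no wall.

The coefficient of $u^\lambda$ on the right of (4.1) is $p_{a_\delta}(\lambda)$. On the left it is a constant. So $a_\delta$ is regular, and $u\in Wa_{\delta'}$ for some $\delta'$. Theorem 1.2(iii) and (2.2) give $\overline{\chi_V(u)}=\chi_V(\zeta u)$ for all $V$, that is, $\bar u\in W\zeta u$. Since $\ell(\bar u)=\ell(u)$ lies on no wall, $\bar u=\zeta u$. Thus the phase of $a_\delta$ has square $\zeta^{-1}$.

Now take $\delta$ trivial and choose $a$ dominant. Since $s^\alpha=\pm1$ for all roots, the ratio $D(sq^{-2y})/D(a)$ is positive whenever $y$ is strictly dominant for $\Phi_s^+$. Comparing coefficients of $(sq^{-2y})^\lambda$ in (4.1) shows that $n_X(y)\ge0$ for all such $y$.

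Suppose that $(x,\alpha^\vee)\notin\mathbf Z$ for a simple root $\alpha$ of $\Phi_s^+$, with reflection $s_\alpha$. Choose $\xi\in P$ strictly dominant for $\Phi_s^+$, with direction so close to a generic point of the wall of $\alpha$ that $(\xi,wx)<(\xi,s_\alpha x)$ for all $w\in W_s\setminus\{1,s_\alpha\}$. Let $X$ be simple with extremal weight $n\xi$, and put $y=s_\alpha x+n\xi$. Then $y-wx$ can be a weight of $X$ only for $w\in\{1,s_\alpha\}$. It is not one for $w=1$, because $y-x\notin n\xi+Q$. So $n_X(y)=-1$. But $y$ is strictly dominant for large $n$, a contradiction.
\end{pf}

\begin{lemma}
Let $b=sq^{-2x}$ be a dominant point of $Wa$. Then $\ker j$ is the annihilator of $L(b)$ in $F$. Every composition factor of $X\ot L(b)$ has the form $L(t)$ with $t\in bq^{2P}$ dominant and regular, and
\begin{equation}
[L(t)]=\sum_{w\in W_s}\sgn(w)[M(wt)].
\end{equation}
\end{lemma}

\begin{pf}
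Put $J=\ker j$. If $JM(b)=M(b)$, then Lemma 1.1 with $g=g'=1$ gives $z\in J\cap Z$ with $z(b)=1$. This contradicts $j(z)=z(a)$. So $JL(b)=0$. By Theorem 1.2(iii), $j(F)$ is a $*$-algebra. A $U$ stable ideal of $j(F)$ containing $f\ne0$ therefore contains $h(f^*f)\neq0$, the invariant component of $f^*f$. So $j(F)$ has no proper nonzero $U$ stable ideal, and $J$ is the whole annihilator.

By Theorem 1.2(i), $\chi_V\in Z$ acts on $X\ot L(b)$ as $\hat\psi$ with $\psi=\Tr_V(\vartheta^{-1}k_{V,X})$. By (2.2), each central character of $X\ot L(b)$ is thus some $a_\delta$, and so is regular.

Let $L'$ be a composition factor. Then $[L']=\sum_{w\in W_s}n_w[M(sq^{-2wy})]$ for some $y\in x+P$ which is strictly dominant for $\Phi_s^+$. Let $\alpha$ be a simple root of $\Phi_s^+$. By Lemma 4.1, there is $y_0\in x+P$ in the closure of the same chamber whose stabilizer in $W_s$ is $\{1,s_\alpha\}$. Tensor $L'$ with the virtual module whose character is the sum of the $W$ orbit of $y_0-y$. The result has character
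$$\sum_{w\in W_s}\ \sum_{\beta\in W(y_0-y)}n_w[M(sq^{-2w(y+\beta)})].$$
The unique point of $W_sy_0$ nearest to $y$ is $y_0$. So the part with the singular central character $sq^{-2y_0}$ is $\sum_wn_w[M(sq^{-2wy_0})]$. This part vanishes by the previous paragraph. Hence $n_{ws_\alpha}=-n_w$ for all $w$ and all simple $\alpha$, which gives (4.2).
\end{pf}

Part (i) of the next result is proved in [DM] outside of five exceptional types.

\begin{proposition}
Let $b=sq^{-2x}$ be a dominant point of $Wa$, and let $\kk'$ be the centralizer of $s$ in $\g$.
\begin{enumerate}
\item[(i)] The map $j$ is surjective.
\item[(ii)] The pairs $\g,\kk'$ and $\g,\kk$ are isomorphic. Moreover $x=\rho_c+\gamma$, where $\rho_c$ is the half sum of $\Phi_s^+$ and $\gamma$ is orthogonal to $\Phi_s$.
\item[(iii)] If $e\in\End_B(X)$ is a projection onto a $K$-type $\delta$, then $\hat e(X\ot L(b))\cong L(u)$, where $u$ is the dominant point of $Wa_\delta$ with phase $s$. The formula $u=bq^{-2\beta}$ defines a bijection between the $K$-types and the weights $\beta\in P$ which are dominant for $\Phi_s^+$.
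\end{enumerate}
\end{proposition}

We call $\beta$ the highest weight of $\delta$.

\medskip
\begin{pf}
For $y\in x+P$ strictly dominant for $\Phi_s^+$, let $S_y$ be the finite-dimensional simple $\kk'$ module of highest weight $y-\rho_c$. By (4.2), the multiplicity of $L(sq^{-2y})$ in $X\ot L(b)$ is $n_X(y)$. This is also the multiplicity of $S_y$ in the classical module $X\ot S_x$.

The modules $V\ot M(b)$ are projective. So the theorem of Joseph and Letzter shows that $F$ maps onto the locally finite part of $\Hom(M(b),L(b))$. The kernel is $\ker j$ by Lemma 4.2. Hence the multiplicity of a simple module $V$ in $j(F)$ is $n_{V^*}(x)$. Since $j(F)\subset\A$, the last assertion of Theorem 1.2 gives
\begin{equation}
[j(F):V]=\dim\Hom_{\kk'}(V,\End S_x)\le[\A:V]=\dim\Hom_\kk(V,\C).
\end{equation}

Let $\Gamma$ and $\Gamma'$ be the monoids of spherical highest weights of the symmetric pairs $\g,\kk$ and $\g,\kk'$. Then $\Gamma'\subset\Gamma$ by (4.3). By Theorem 1.2(iv), $j(F)$ has a highest weight vector of weight $2\lambda$ for each $\lambda\in\Gamma$. On the other hand, the left side of (4.3) is the multiplicity in the sections of a homogeneous vector bundle on the classical affine symmetric space of $\kk'$. The highest weight sections form a finitely generated module over the highest weight functions. So $2\Gamma$ lies in finitely many translates of $\Gamma'$.

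Thus $\Gamma$ and $\Gamma'$ span the same subspace of $E$. This subspace is the $-1$ eigenspace of the orthogonal involution $\Theta$, which determines the Satake diagram. So the two pairs are isomorphic and $\Gamma=\Gamma'$. Now (4.3) is an equality, which proves (i). It also shows that $\End S_x$ has no nontrivial constituent. So $\dim S_x=1$, which proves (ii).

Put $L_\delta=\hat e(X\ot L(b))$. It is nonzero because $\A$ acts faithfully on $L(b)$. If $\delta$ has multiplicity $m_\delta$ in $X$, then
$$n_X(y)=\sum_\delta m_\delta\,[L_\delta:L(sq^{-2y})].$$
The last assertion of Theorem 1.2, applied to $X^*\ot X$, gives $\sum m_\delta^2=\sum n_X(y)^2$. Hence the $L_\delta$ are simple and pairwise nonisomorphic. The central character of $L_\delta$ is $a_\delta$, and every $S_y$ occurs in some $X\ot S_x$. This proves (iii).
\end{pf}

Let $w_0$ be the longest element of $W$. Twisting by the diagram automorphism $-w_0$ shows that (4.2) also holds for the dominant points of $Wa^{-1}$. These points too have the form given in (ii).

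\section{Classification of the discrete series}

In each regular $W$ orbit in $T$, fix a point $t$ with $\ell(t)$ dominant for $\Phi^+$. A {\it parameter} is a triple $(b_1,b_2,t)$ in which $b_1\in Wa^{-1}$ and $b_2\in Wa$ are dominant, $t$ is one of the chosen points, and $t\in b_1b_2q^{2P}$. Let $s_i$ be the phase of $b_i$. Let $\mathfrak p$ be the Kostant partition function of the set $\{\alpha\in\Phi^+\,|\,s_1^\alpha=-1\}$ of positive noncompact roots. The following is the main result of the paper.

\begin{theorem}
The discrete series is in bijection with the set of parameters. The representation $\pi$ attached to $(b_1,b_2,t)$ has infinitesimal character $Wt$ and formal degree $D_0|D(t)|/|D(a)|^2$. If $u$ is the dominant point of $Wa_\delta$ with phase $s_2$, then
\begin{equation}
\dim\Hom_B(\delta,\pi)=\sum_{w\in W_{s_2}}\sgn(w)\,\mathfrak p\big(w\ell(u)+\ell(b_1)-\rho-\ell(t)\big).
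\end{equation}
\end{theorem}

The dominant points of $Wa$ correspond to the $W$ conjugates of the coset $aq^{2P}$, whose stabilizer is $W_K$. So the parameters correspond to the $W$ orbits of triples formed by a conjugate of $a^{-1}q^{2P}$, a conjugate of $aq^{2P}$, and a regular point of their product. Moving the first coset to $a^{-1}q^{2P}$ gives the description in Theorem B. In particular, parameters exist, so Theorem 5.1 also completes the proof of Theorem A.

The proof takes three lemmas. Embed $U$ in $U\ot\End(X)\ot U$ by the iterated coproduct, and let $\CC_X$ be its centralizer. Given a parameter, set
$$\Pi(X)=\Hom_U\big(M(t),\,L(b_1)\ot X\ot L(b_2)\big).$$
This is a finite-dimensional $\CC_X$ module. We will show that it is $\Hom_\D(\pi,L^2(X))$.

Regard each $U$ module $N$ as a right module by $n\cdot f=S^{-1}(f)n$. An element $\Psi$ of $U\ot\End(X)\ot U$ is then the same as a linear map $\varphi:X\to U\ot X\ot U$, acting on $N\ot X\ot L$ by $n\ot x\ot v\mapsto n\cdot\varphi(x)\cdot v$. We have
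$$u(n\cdot f)=(u_{(1)}n)\cdot(\ad u_{(2)})f,\qquad u(fv)=((\ad u_{(1)})f)(u_{(2)}v).$$
So $\Psi$ commutes with $U$ exactly when $\varphi$ is $U$ linear for the adjoint action on the outer factors. In that case the outer legs of $\varphi$ span finite-dimensional submodules. Hence
$$\CC_X=\Hom_U(X,F\ot X\ot F).$$
For $u\in T$, let $h_u$ be the invariant projection of $F$ onto $Z$ followed by evaluation at $u$. Put $\omega_{u,v}(\Psi)=\Tr_X((h_u\ot1\ot h_v)\varphi)$.

\begin{lemma}
There is a surjective algebra map $\CC_X\to\HH_X$ which sends $\chi_V\in Z$ to $z_V$ and pulls $\omega$ back to $\omega_{a,a}$.
\end{lemma}

\begin{pf}
Let $F$ act through $j$ on the right of $N=\A$, and through $\epsilon j$ on $L=\C$. The resulting action of $\CC_X$ on $\A\ot X$ is the composite
$$\Hom_U(X,F\ot X\ot F)\to\Hom_U(X,\A\ot X\ot\A)\cong\Hom_B(X,\A\ot X).$$
It is onto by Proposition 4.3(i) and complete reducibility. The assertion about $\omega$ follows from $hj=h_a$ and $\Tr_X(\hat\psi)=\Tr_X(\psi)$.

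The element $\chi_V$ acts on $N\ot X\ot L$ as $\Tr_V(c^2_{V,N\ot X\ot L})$. Moving $N$ past $\ev$ and $\coev$ rewrites this operator as
$$(1\ot\ev\ot1)\big((c^{2}_{N,V^*})^{-1}\ot c^2_{V,X\ot L}\big)(1\ot\coev\ot1).$$
The $R$-matrix is fixed by $S\ot S$. So $(1\ot\ev)((c^{2}_{N,V^*})^{-1}\ot1)$ is the right action on $N$ of the entries of $\vartheta_Vm_V^{-1}$. Under $j$ and $\epsilon j$, the two double braidings therefore become $\vartheta_V\hat\K_V^{-1}$ and $\vartheta_V^{-1}k_{V,X}$. The result is the restriction of $z_V$ to $1\ot X$.
\end{pf}

We use the same symbol for an element of $\CC_X$ and its image in $\HH_X$. Let $e_t\in\NN_X$ be the spectral projection of the point $Wt$.

\begin{lemma}
If $t$ is not regular, then $e_t=0$. If $t$ is one of the chosen regular points, then for all $\Psi\in\CC_X$,
\begin{equation}
\omega(\Psi e_t)=\sum_{(b_1,b_2,t)}\frac{D_0\,D(t)}{D(b_1)D(b_2)}\,\tr(\Psi\,|\,\Pi(X)),
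\end{equation}
where the sum is over the parameters with last entry $t$.
\end{lemma}

\begin{pf}
Given an operator $f$ on $N\in\OO$, let ${\rm ch}_N(f)$ be the trace of $f\tau(-2\lambda)$ on $N$, regarded as a formal sum of exponentials in $\lambda$. Note that $D(q^{-2\lambda}){\rm ch}_{M(t)}(1)=t^\lambda$. We claim that
$$D(q^{-2\lambda})\,{\rm ch}_{M(u)\ot X\ot M(v)}(\Psi)=(uv)^\lambda R(u,v;\lambda).$$
Here $R$ is the expansion of a finite sum of fractions as in (3.1), with $\alpha_i\in\Phi^+$ and with coefficients which are Laurent polynomials in $u$ and $v$.

The trace is a sum of products of traces on the three factors. So it is enough to consider ${\rm ch}_{M(v)}(f)$ for a PBW monomial $f$ of weight zero. If $f$ is group-like, the required form follows from the character of $M(v)$. Otherwise $f$ ends in a root vector of some weight $\alpha\in\Phi^+$. Move this root vector around the trace. The generators $q$-commute in the graded algebra of the De Concini--Kac filtration ([DK]). So for some $\kappa>0$, $(1-\kappa q^{2(\alpha,\lambda)}){\rm ch}_{M(v)}(f)$ is a combination of traces of monomials of lower degree, multiplied by powers of $q^{2(\alpha,\lambda)}$. Induction gives the claim with coefficients which are Laurent polynomials in the highest weights. Averaging over the twists makes them Laurent polynomials in $u$ and $v$.

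Now let $u=q^{-2y}$ and $v=q^{-2y'}$, with $y,y'\in P$ regular dominant. Then $Y=L(u)\ot X\ot L(v)$ is finite-dimensional. The left and right quantum traces of a $U$ linear map agree. So we may compute $\Tr_Y(\Psi)$ by closing $L(v)$ on the right and then $L(u)$ on the left. This gives
$$D_0^2\Tr_Y(\Psi)=D(u)D(v)\,\omega_{u^{-1},v}(\Psi).$$
By Weyl's character formula, $D(q^{-2\lambda}){\rm ch}_Y(\Psi)$ is the alternating sum of the corresponding expressions for Verma modules. Fix $\lambda\in P$, evaluate this identity at $\lambda+\eta\rho$, and take the constant term in $\eta$. Together with (1.2), this yields
\begin{multline}
D(u)D(v)\,\omega_{u^{-1},v}(\chi_\lambda\Psi)\\
=D_0\sum_{w,w'\in W}\sgn(ww')\,(wu\cdot w'v)^\lambda\reg R(wu,w'v;\lambda),
\end{multline}
up to terms which are nonconstant monomials in $y,y'$ times Laurent polynomials in $u,v$. Products of monomials and exponentials are linearly independent on the regular dominant weights. So these extra terms add up to zero, and (5.3) holds for all $u,v\in T$.

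Take $u=a^{-1}$ and $v=a$. By Lemma 5.2, the left side of (5.3) becomes $D(a^{-1})D(a)\omega(\chi_\lambda\Psi)$. Now $f\mapsto\omega(f\Psi)$ is given on $\C[T]^W$ by a $W$ invariant complex measure with compact support in $T^h$, which gives the mass $\omega(\Psi e_t)$ to $Wt$. So Proposition 3.3(ii) applies. For singular $t$ it gives $\omega(e_t)=0$, and hence $e_t=0$.

For regular $t$, group the Verma modules by (4.2), using
$$\sum_{b\in Wa}\frac{[M(b)]}{D(b)}=\sum_{b\in Wa\ {\rm dominant}}\frac{[L(b)]}{D(b)}$$
and the same identity for $a^{-1}$. This is legitimate because traces of elements of $U$ are additive on exact sequences. We find that $\omega(\Psi e_t)$ is the coefficient of $t^\lambda$ in
$$\sum_{b_1,b_2}\frac{D_0\,D(t)}{D(b_1)D(b_2)}\,D(q^{-2\lambda})\,{\rm ch}_{L(b_1)\ot X\ot L(b_2)}(\Psi).$$
Decompose each tensor product into the generalized eigenspaces of $\Psi$, which are $U$ submodules. Since $t$ is dominant, the coefficient of $[M(t)]$ in such a submodule $N$ is $\dim\Hom_U(M(t),N)$. This proves (5.2).
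\end{pf}

\begin{lemma}
Each $\Pi(X)$ is zero or a simple $\CC_X$ module. The nonzero modules attached to different parameters with the same $t$ are not isomorphic. For each parameter there is an $X$ with $\Pi(X)\ne0$.
\end{lemma}

\begin{pf}
Conjugation by the braiding identifies $U\ot\End(X)\ot U$ with $A=\End(X)\ot U\ot U$, compatibly with the embeddings of $U$. Our tensor product becomes $N=X\ot L(b_1)\ot L(b_2)$. The $\ad$-locally finite part $A_0$ of $A$ is a subalgebra which contains $\End(X)\ot F\ot1$. A subspace of $N$ stable under the latter has the form $X\ot L(b_1)\ot L'$. If it is also $U$ stable, then $L'$ is $U$ stable, because $1\ot u=(S(u_{(1)})\ot1)\Delta(u_{(2)})$. So $N$ is simple under the joint action of $A_0$ and $U$. Hence $A_0g(M(t))=N$ for every nonzero $g\in\Pi(X)$, and Lemma 1.1 shows that $\CC_Xg=\Pi(X)$.

Let $N'$ and $\Pi'(X)$ belong to another parameter $(b_1',b_2',t)$. The phase of $t$ is $s_1s_2$, so $b_1$ and $b_1'$ have different phases. Thus $L(b_1)\not\cong L(b_1')$ over $F$, and so $N\not\cong N'$ over $A_0$. If $g\in\Pi(X)$ and $g'\in\Pi'(X)$ are nonzero, it follows that the image of $(g,g')$ generates $N\oplus N'$. By Lemma 1.1, some element of $\CC_X$ fixes $g$ and kills $g'$. So no isomorphism sends $g$ to $g'$.

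Finally, let $\beta=n\rho$ with $n$ large. For a suitable simple $X$, the highest weight of $N$ is that of $M(tq^{-2\beta})$, so there is a nonzero map $M(tq^{-2\beta})\to N$. Let $V$ be simple with highest weight $\beta$. The Verma factors of $V\ot M(t)$ are the $M(tq^{-2\beta'})$, where $\beta'$ is a weight of $V$. Suppose that $tq^{-2\beta'}=w(tq^{-2\beta})$. Since $\ell(t)$ is dominant, comparing norms shows that $\beta'=w'\beta$ for some $w'$ which fixes $\ell(t)$. Since $\ell(t)+\beta$ lies on no wall, $w=w'$. Then $w$ fixes $t$, so $w=1$. Hence $M(tq^{-2\beta})$ is a direct summand of $V\ot M(t)$, and $\Pi(V^*\ot X)\ne0$.
\end{pf}

\noindent
{\bf Proof of Theorem 5.1:} Every representation in the discrete series lies in some $e_tL^2(X)$, and $t$ is regular by Lemma 5.3. Fix $t$ and $X$.

By (5.2) and Lemma 5.2, the functional $\Psi\mapsto\omega(\Psi e_t)$ vanishes on an ideal of finite codimension in $\HH_X$. If $\Psi$ lies in this ideal, so does $\Psi^*\Psi$. Then $\Psi e_t=0$, because $\omega$ is faithful. Thus $e_t\HH_X$ is finite-dimensional. Restriction to $1\ot X$ embeds $\NN_X$ in $\Hom_B(X,L^2(X))$, and $\HH_X$ is dense in the latter. Therefore
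\begin{equation}
e_t\HH_X=e_t\NN_X=\Hom_B(X,e_tL^2(X)).
\end{equation}

It follows that $e_tL^2(X)$ is a finite sum of irreducible representations $\pi$, and that the spaces $\Hom_\D(\pi,L^2(X))$ are pairwise nonisomorphic simple $\CC_X$ modules. By (5.2), $\omega$ is a trace on $e_t\NN_X$. So
$$\omega(\Psi e_t)=\sum_\pi d(\pi)\tr\big(\Psi\,|\,\Hom_\D(\pi,L^2(X))\big),$$
where $d(\pi)>0$ is the value of $\omega$ on the projection onto any copy of $\pi$.

Compare this with (5.2), using Lemma 5.4 and the linear independence of characters. We obtain a bijection between these $\pi$ and the parameters $(b_1,b_2,t)$ with $\Pi(X)\ne0$, under which
$$\Hom_\D(\pi,L^2(X))\cong\Pi(X),\qquad d(\pi)=\frac{D_0D(t)}{D(b_1)D(b_2)}=\frac{D_0|D(t)|}{|D(a)|^2}.$$
The modules for $X$ are cut out of those for $X\oplus Y$ by an idempotent of $\CC_{X\oplus Y}$. So these bijections are compatible as $X$ varies. By Lemma 5.4 every parameter occurs for some $X$.

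It remains to prove (5.1). Choose $X$ so that it contains $\delta$ and so that $\pi$ occurs in $L^2(X)$. Let $e\in\End_B(X)$ be a projection onto $\delta$. By (5.4), every $B$ map from $\delta$ to $\pi$ extends to a bounded intertwiner on $L^2(\delta)$. So $\dim\Hom_B(\delta,\pi)$ is the rank of $e$ on $\Hom_\D(\pi,L^2(X))$. On $\Pi(X)$, the element $e$ acts through $1\ot\hat e$. By Proposition 4.3(iii), its rank there is the coefficient of $[M(t)]$ in $[L(b_1)\ot L(u)]$. By (4.2) and Proposition 4.3(ii), the weight of $L(b_1)$ which lies $\beta$ below the highest has multiplicity $\mathfrak p(\beta)$. Hence
$$[L(b_1)\ot L(u)]=\sum_{w\in W_{s_2}}\sum_\beta\sgn(w)\,\mathfrak p(\beta)\,[M(b_1\,w(u)\,q^{2(\rho+\beta)})],$$
and (5.1) follows. $\Box$

\section{Appendix: Index of notation}

\begin{tabbing}
$\HH_X,\ \NN_X,\ \omega$\qquad\quad\=\kill
Section 1:\\
$\ell(t),\ T_y$\>$\ell(sq^{-2y})=y$, and the fiber of $\ell$ over $y$\\
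$D,\ D_0,\ \chi_\lambda$\>Weyl denominator, $D(q^{-2\rho})$, and $A_\lambda/D$\\
$\Tr_V$\>partial quantum trace\\
$F,\ m_V$\>locally finite part of $U$, and its generating matrices\\
$M(t),\ L(t)$\>Verma and simple modules with central character $t$\\
$k_{V,H},\ \K_V$\>$K$-matrices (Theorem 1.2)\\
$\A,\ h$\>quantized function algebra and Haar state\\
$\HH_X,\ \NN_X,\ \omega$\>Hecke algebra, commutant on $L^2(X)$, its functional\\[6pt]
Section 2:\\
$\hat\psi,\ z_V$\>equivariant extension of $\psi$, and Definition 2.1\\
$T^h,\ \mu_\delta,\ a_\delta$\>$\{t\,|\,\bar t\in W\sigma(t)\}$, spectral measure, and (2.2)\\[6pt]
Sections 4 and 5:\\
$a,\ j$\>$a_\delta$ for trivial $\delta$, and the map $F\to\A$\\
$\CC_X,\ \Pi(X)$\>centralizer of $U$, and the module of a parameter\\
$e_t$\>spectral projection of $Wt$
\end{tabbing}

\bigskip
\centerline{REFERENCES}
\medskip
\begingroup
\setlength{\parindent}{0pt}\setlength{\parskip}{5pt}

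[BK] M. Balagovi\'c and S. Kolb, Universal K-matrix for quantum symmetric pairs, {\it J. Reine Angew. Math.} {\bf 747} (2019), 299--353.

[BBJ] D. Ben-Zvi, A. Brochier, and D. Jordan, Quantum character varieties and braided module categories, {\it Selecta Math.} {\bf 24} (2018), 4711--4748.

[BG] J. Bernstein and S. Gelfand, Tensor products of finite and infinite dimensional representations of semisimple Lie algebras, {\it Compositio Math.} {\bf 41} (1980), 245--285.

[D] K. De Commer, Quantisation of semisimple real Lie groups, arXiv:2404.05397.

[DD1] K. De Commer and J. R. Dzokou Talla, Quantum $SL(2,\mathbf R)$ and its irreducible representations, arXiv:2107.04258.

[DD2] K. De Commer and J. R. Dzokou Talla, Invariant integrals on coideals and their Drinfeld doubles, arXiv:2112.07476.

[DM] K. De Commer and M. Matassa, Quantum flag manifolds, quantum symmetric spaces and their associated universal K-matrices, {\it Adv. Math.} {\bf 366} (2020), 107029.

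[DNTY] K. De Commer, S. Neshveyev, L. Tuset, and M. Yamashita, Ribbon braided module categories, quantum symmetric pairs and Knizhnik--Zamolodchikov equations, {\it Comm. Math. Phys.} {\bf 367} (2019), 717--769.

[DK] C. De Concini and V. Kac, Representations of quantum groups at roots of 1, {\it Progr. Math.} {\bf 92}, Birkh\"auser (1990), 471--506.

[EV] P. Etingof and A. Varchenko, Traces of intertwiners for quantum groups and difference equations, I, {\it Duke Math. J.} {\bf 104} (2000), 391--432.

[G] Y. Gaudillot-Estrada, Covariant representations of algebraic group actions and applications, arXiv:2603.06259.

[GKK] W. Groenevelt, E. Koelink, and J. Kustermans, The dual quantum group for the quantum group analogue of the normalizer of $SU(1,1)$ in $SL(2,\C)$, {\it Int. Math. Res. Not.} (2010), 1167--1314.

[HC] Harish-Chandra, Discrete series for semisimple Lie groups, II, {\it Acta Math.} {\bf 116} (1966), 1--111.

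[HS] H. Hecht and W. Schmid, A proof of Blattner's conjecture, {\it Invent. Math.} {\bf 31} (1975), 129--154.

[HO] G. Heckman and E. Opdam, Yang's system of particles and Hecke algebras, {\it Ann. of Math.} {\bf 145} (1997), 139--173.

[Ja] J. C. Jantzen, Darstellungen halbeinfacher algebraischer Gruppen und zugeordnete kontravariante Formen, {\it Bonner Math. Schriften} {\bf 67} (1973).

[Jo] A. Joseph, {\it Quantum Groups and Their Primitive Ideals}, Springer (1995).

[JL] A. Joseph and G. Letzter, Verma module annihilators for quantized enveloping algebras, {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 28} (1995), 493--526.

[KS] E. Koelink and J. Stokman, Fourier transforms on the quantum $SU(1,1)$ group, {\it Publ. Res. Inst. Math. Sci.} {\bf 37} (2001), 621--715.

[Ko] S. Kolb, Braided module categories via quantum symmetric pairs, {\it Proc. London Math. Soc.} {\bf 121} (2020), 1--31.

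[KoS] S. Kolb and J. Stokman, Reflection equation algebras, coideal subalgebras, and their centres, {\it Selecta Math.} {\bf 15} (2009), 621--664.

[L1] G. Letzter, Harish-Chandra modules for quantum symmetric pairs, {\it Represent. Theory} {\bf 4} (2000), 64--96.

[L2] G. Letzter, Quantum zonal spherical functions and Macdonald polynomials, {\it Adv. Math.} {\bf 189} (2004), 88--147.

[L3] G. Letzter, Invariant differential operators for quantum symmetric spaces, II, arXiv:math/0406194.

[M] A. Mudrov, Vector bundles on quantum conjugacy classes, arXiv:2201.04568.

[SV] \v S. \v Spenko and M. Van den Bergh, Non-commutative resolutions of quotient singularities for reductive groups, {\it Invent. Math.} {\bf 210} (2017), 3--67.

[VY1] C. Voigt and R. Yuncken, {\it Complex Semisimple Quantum Groups and Representation Theory}, Lecture Notes in Math. {\bf 2264}, Springer (2020).

[VY2] C. Voigt and R. Yuncken, The Plancherel formula for complex semisimple quantum groups, arXiv:1906.02672.

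\endgroup
\end{document}
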